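\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Diff}{\mathrm{Diff}_{0}}
\newcommand{\lv}{\ell_{\mathrm{vol}}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{Slow isotopies of volume-preserving diffeomorphisms and Shnirelman's inequality in the uniform norm}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $Q$ be the open unit cube of dimension $n\geq 3$ and let $f$ be a volume-preserving diffeomorphism of $Q$ which is the time-one map of a compactly supported smooth flow. We prove that $f$ is the time-one map of a smooth incompressible flow whose maximal speed exceeds that of the given flow by a factor depending only on $n$. Hence these diffeomorphisms form a group of finite diameter for the $L^{\infty}$ metric. This is the endpoint case of a theorem by Shnirelman. In dimension three, we bound the speed by a universal multiple of $\sup|f(x)-x|$ (Schiffer and Zizza had obtained such a bound for discontinuous flows which permute small cubes). We deduce that, for $n=3$ and $n\geq5$, every length function on the identity component of the group of volume-preserving homeomorphisms of the $n$-sphere is bounded.
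\end{abstract}

\section{Slow isotopies of volume-preserving diffeomorphisms}

Suppose that the particles of a fluid are not allowed to move faster than a given speed. How long does it take to bring them to a prescribed configuration? If the fluid is compressible, the answer is simple: one contracts the fluid, rearranges it at a tiny scale and expands it again.

To make this precise, denote by $\Diff(U)$ the group of $C^\infty$ diffeomorphisms of an open set $U\subset\R^n$ which are joined to the identity by a compactly supported isotopy. Paths of maps are smooth in space and piecewise smooth in time, and $\|\cdot\|$ is the supremum norm. The \emph{length} of a path of maps $(g_t)$ is $\int\|\partial_tg_t\|\,dt$. It is invariant under right composition by a diffeomorphism. Therefore the infimum of the lengths of the isotopies from the identity to $f$ is a symmetric and subadditive function of $f$.

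\begin{proposition}\label{shrink}
Let $U$ be a bounded convex open set. Any $f\in\Diff(\R^n)$ supported in $U$ is joined to the identity by an isotopy supported in $U$ of length at most $3\operatorname{diam}U$.
\end{proposition}

\begin{proof}
Suppose that $0\in U$. Let $\psi$ be a cut-off function supported in $U$ and equal to $1$ on $\supp f$. The flow $(c_t)_{0\leq t<1}$ of the field $-\frac{x}{1-t}\psi(\frac{x}{1-t})$ has speed at most $\operatorname{diam}U$, and $c_tfc_t^{-1}$ is the conjugate of $f$ by the homothety of ratio $1-t$. For $t$ close to $1$, rescaling an isotopy from the identity to $f$ gives an arbitrarily short isotopy from the identity to this conjugate.
\end{proof}

An incompressible fluid cannot be contracted. Let $Q=(0,1)^n$ and let $G$ be the group of volume-preserving elements of $\Diff(Q)$. It is connected by a theorem of Moser \cite{Mos}. If velocities are measured with the $L^2$ norm, the lengths of paths in $G$ define the distance $\mathrm{dist}_2$ of ideal hydrodynamics (see \cite{AK}). Shnirelman proved that its diameter is finite in dimension at least three, in the following strong form (see \cite{Sh1,Sh2}).

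\begin{theorem}[Shnirelman]
Let $n\geq3$. There exists $C$ such that $\mathrm{dist}_2(\Id,f)\leq C\|f-\Id\|_{L^2}^{2/(n+4)}$ for any $f\in G$.
\end{theorem}

The optimal exponent was found by Schiffer and Zizza in \cite{SZ}.

\begin{theorem}[Schiffer--Zizza]
Let $n\geq 3$. The above inequality holds with exponent $1$. Moreover, for $1\leq p\leq\infty$, any map $\psi$ which permutes by translations the cubes of a regular subdivision of $Q$ is the time-one map of a divergence-free field $u_t$, of bounded variation in space, with $\int_0^1\|u_t\|_{L^p}\,dt\leq C_{p,n}\|\psi-\Id\|_{L^p}$.
\end{theorem}

The flows in the second statement tear the fluid. To pass from such flows to diffeomorphisms, one uses that sets of small volume are negligible for the $L^2$ norm. This is no longer true when $p=\infty$. A smooth flow has to carry every curve to its image, however long and tangled that image is, without letting the curve cross itself and without exceeding the speed limit at a single point. To our knowledge, even the finiteness of the diameter was open in this case. The goal of this article is to treat it.

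\begin{definition}
For $f\in G$, we denote by $\ell(f)$ (respectively $\lv(f)$) the infimum of the lengths of the isotopies from the identity to $f$ in $\Diff(Q)$ (respectively in $G$).
\end{definition}

Clearly $\|f-\Id\|\leq\ell(f)\leq\lv(f)$. After a change of time, $f$ is the time-one map of a smooth compactly supported divergence-free field $v_t$ with $|v_t(x)|\leq2\lv(f)$ for all $t$ and $x$. The following theorem is proved in Section \ref{general}.

\begin{theorem}\label{main}
Let $n\geq3$. There exists a constant $C$, depending only on $n$, such that $\lv(f)\leq C\ell(f)$ for any $f\in G$.
\end{theorem}

With Proposition \ref{shrink}, it gives the following corollary.

\begin{corollary}\label{diameter}
If $n\geq3$, the function $\lv$ is bounded on $G$.
\end{corollary}

In Section \ref{three}, we obtain the sharp inequality in dimension three. In this dimension, $G$ contains all the compactly supported volume-preserving diffeomorphisms of $Q$, by a theorem of Cerf \cite{Ce}.

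\begin{theorem}\label{sharp}
Let $n=3$. There exists $C$ such that, for any $f\in G$,
$$\|f-\Id\|\leq\lv(f)\leq C\|f-\Id\|.$$
\end{theorem}

\begin{remark}
These statements fail for $n=2$, where the $L^2$ diameter is already infinite (see \cite{ER}).
\end{remark}

The idea of the proof is to put all the mass of the fluid in small balls centred at the points of a fine lattice, and to regard the rest as massless. The balls are permuted as in the discrete approaches to Shnirelman's theorem. The massless part contains all the knotting, but it can be contracted. A degenerate form of Moser's construction turns these motions into a smooth incompressible flow which ends exactly at $f$.

We do not prove the sharp inequality in higher dimensions. By Theorem \ref{main}, it is equivalent to the following statement, in which the isotopies need not preserve volume.

\begin{conjecture}
For $n\geq4$, there exists $C$ such that $\ell(f)\leq C\|f-\Id\|$ for any $f\in G$.
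\end{conjecture}

\section{Length functions on groups of volume-preserving homeomorphisms}

\begin{definition}
A \emph{length function} on a group is a function $\nu$ with values in $[0,+\infty)$ such that $\nu(1)=0$, $\nu(g^{-1})=\nu(g)$ and $\nu(gh)\leq\nu(g)+\nu(h)$. The group is \emph{strongly bounded} if all its length functions are bounded.
\end{definition}

The homeomorphism group of a sphere is strongly bounded, by work of Calegari, Freedman and Cornulier \cite{CF}. Denote by $\mathcal H$ the identity component of the group of volume-preserving homeomorphisms of the round sphere $\mathbb S^n$. Le Roux and Mann observed in \cite{LM} that $\mathcal H$ is not strongly bounded when $n=2$.

\begin{theorem}\label{bergman}
If $n=3$ or $n\geq5$, the group $\mathcal H$ is strongly bounded.
\end{theorem}

We use two known results. First, in these dimensions, any element of $\mathcal H$ is a uniform limit of volume-preserving diffeomorphisms (Munkres, M\"uller, Oh and Sikorav, see \cite{Mu}). Second, by the local contractibility, fragmentation and perfectness theorems of Fathi \cite{Fa}, $\mathcal H$ is a Polish group and, for any $r>0$, it is generated by the set $\Sigma_r$ of commutators of two elements supported in a common ball of radius $r$.

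\begin{lemma}\label{coarse}
For any neighbourhood $V$ of the identity in $\mathcal H$, there exists $N$ such that $\mathcal H=V^N$.
\end{lemma}

\begin{proof}
It suffices to find $N$ such that $V^N$ is dense. By \cite{GS}, two volume forms on $\R^n$ with the same finite total mass are diffeomorphic. Hence, up to a constant factor, there is a volume-preserving diffeomorphism from $Q$ to the complement of a pole of $\mathbb S^n$. It extends continuously to $\overline Q$. By Corollary \ref{diameter}, the copy of $G$ that it defines in $\mathcal H$ is contained in a power of $V$. So is the compact group $SO(n+1)$.

It remains to see that $SO(n+1)\,G$ is dense. Take a diffeomorphism of $\mathbb S^n$ which preserves volume and orientation. After composition with a rotation, it fixes the pole. By Moser's theorem, a volume-preserving modification in an arbitrarily small ball makes it the identity near the pole. It is then a compactly supported diffeomorphism of $Q$, and its product with the inverse of a tiny homothetic copy of itself belongs to $G$.
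\end{proof}

\begin{proof}[Proof of Theorem \ref{bergman}]
We combine a diagonal argument as in \cite{Be} with a commutator trick of Avila (see \cite{LM}). The sets $\Sigma_r^m$ are analytic, symmetric and cover $\mathcal H$. By the theorems of Baire and Pettis, one of them is a neighbourhood of the identity. By Lemma \ref{coarse}, one of them is $\mathcal H$.

Suppose that a length function $\nu$ is unbounded. Then it is unbounded on each $\Sigma_r$. Given an open ball $U$, finitely many rotations suffice to send any small enough ball into $U$. Hence $\nu$ is unbounded on the commutators of elements supported in $U$.

Take a strictly monotone sequence of points $x_j$ on a short geodesic arc. Let $U_j$ be a ball centred at $x_j$ whose radius is less than a tenth of the distance from $x_j$ to the other points. Let $\varrho_j$ be a rotation which fixes $x_j$ and turns the arc by a right angle. Then $\varrho_j(U_k)$ meets $U_{k'}$ only if $k=k'=j$. Choose $a_j,b_j$ supported in $U_j$ with $\nu([a_j,b_j])\geq j+4\nu(\varrho_j)$, and set $a=\prod a_j$ and $b=\prod\varrho_j^{-1}b_j\varrho_j$. We have $[a,\varrho_jb\varrho_j^{-1}]=[a_j,b_j]$. Thus $j\leq2\nu(a)+2\nu(b)$ for any $j$, a contradiction.
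\end{proof}

\section{Stability properties of degenerate Moser maps}

From now on $n\geq3$, and $C$ denotes various constants which depend only on $n$. If $\rho$ is a density, $g_*\rho$ is the density of the image measure.

\begin{definition}
A bounded smooth vector field $W$ on $\R^n$ is \emph{admissible} if the function $\rho_W=1+\dv W$ is nonnegative and every forward orbit of $W$ meets $\{\rho_W>0\}$.
\end{definition}

To such a field we associate the following system on $\R^n\times\R$:
\begin{equation}\label{system}
\dot x=W(x),\qquad \dot s=(1-s)\rho_W(x)+s.
\end{equation}
Start from $(x,0)$. As long as $s\leq1$, we have $\dot s\geq(1-s)\rho_W$ and $\dot s\geq s$. By the first inequality $s$ becomes positive, and by the second it then reaches $1$. Denote by $(K_W(x),1)$ the point reached. When $\rho_W>0$, this is the map constructed by Moser in \cite{Mos}. What matters here is that it remains smooth when $\rho_W$ vanishes.

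\begin{lemma}\label{moser}
The following properties hold for admissible fields.
\begin{enumerate}
\item The point $K_W(x)$ depends smoothly on $x$, and on any parameter on which $W$ depends smoothly.
\item If $\inf\rho_W>0$, then $K_W$ is a diffeomorphism and $(K_W)_*\rho_W=1$.
\item If $\phi\in\Diff(\R^n)$ preserves volume, then $K_{\phi_*W}=\phi K_W\phi^{-1}$.
\item Suppose that $W_t$, $\rho_{W_t}$ and their first derivatives in $(t,x)$ are bounded by $A$, and that the integral of $\rho_{W_t}$ along any orbit of $W_t$ during a time $A$ is at least $1/A$. Then $DK_{W_t}$ and $\partial_tK_{W_t}$ are bounded in terms of $A$ and $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $\{s=1\}$ we have $\dot s=1$, so the first point follows from the implicit function theorem. If $\inf\rho_W>0$, then $K_W$ is the time-one map of the bounded field $W/((1-s)\rho_W+s)$, with $s$ as time. The system \eqref{system} is divergence-free, with flux $\rho_W$ through $\{s=0\}$ and flux $1$ through $\{s=1\}$. This proves the second point. For the third one, $\phi\times\Id$ conjugates the two systems. For the last one, the two inequalities on $\dot s$ bound the hitting time by $A-\log(1-e^{-1/A})$, and we apply Gronwall's lemma.
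\end{proof}

Let $B$ be the closed ball of radius $1/10$ centred at $0$. We call the sets $B_p=p+B$, for $p\in\Z^n$, \emph{the balls}. Fix a smooth $\Z^n$-periodic function $\beta\geq0$ with mean $1$, which is supported in $\bigcup(p+\frac12B)$ and radial on each ball. Let $W_0$ be a periodic admissible field with $\rho_{W_0}=\beta$. It will be chosen in Proposition \ref{move}.

\begin{definition}
A \emph{state} is a pair $(g,W)$, where $g\in\Diff(\R^n)$ and $W$ is an admissible field, equal to $W_0$ outside a compact set, such that $\rho_W=g_*\beta$. The \emph{length} of a path of states $(g_t,W_t)$ is the length of the path of maps $K_{W_t}g_t$. The path is \emph{supported} in a compact set $E$ if $g_t=\Id$ and $W_t=W_0$ outside $E$.
\end{definition}

We will use two operations on paths of states. If $k_*\beta=\beta$, the path $(g_tk,W_t)$ has the same length as $(g_t,W_t)$. If $\phi$ preserves volume, the path $(\phi g_t,\phi_*W_t)$ is at most $\mathrm{Lip}(\phi)$ times longer, by Lemma \ref{moser}.

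\begin{proposition}\label{regular}
There exists $C_0$, depending only on $W_0$, with the following property. Let $f$ preserve volume. Suppose that a path of states of length $L$, supported in $E$, joins $(\Id,W_0)$ to $(f,f_*W_0)$. Then the identity is joined to $f$ by a volume-preserving isotopy of length at most $L+1$, supported in the $C_0$-neighbourhood of $E$.
\end{proposition}

\begin{proof}
Let $(g_t,W_t)_{0\leq t\leq1}$ be the path and $v_t$ the velocity field of $(g_t)$. Set $U_t=-\int_0^t((g_u)_*1)\,v_u\,du$. The continuity equation gives $1+\dv U_t=(g_t)_*1$. In particular $\dv U_1=0$. Hence the field $V_t=U_t-tU_1$ satisfies the same equation. It is supported in $E$ and vanishes for $t=0$ and $t=1$.

For $0\leq\lambda\leq1/2$, set $W_t^\lambda=(1-\lambda)W_t+\lambda V_t$. This field is admissible, with density $(g_t)_*((1-\lambda)\beta+\lambda)$. For $\lambda>0$, by Lemma \ref{moser},
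$$f^\lambda_t=K_{W_t^\lambda}\circ g_t\circ K_{W_0^\lambda}^{-1}$$
is a volume-preserving isotopy starting from the identity. As $W_1^\lambda=f_*W_0^\lambda$, the third point of the lemma gives $f_1^\lambda=f$.

By periodicity, the orbit of $W_0^\lambda$ from $x$ to $K_{W_0^\lambda}(x)$ has length at most some $C_0$ independent of $x$ and $\lambda$. If this arc misses $E$, then $K_{W_t^\lambda}g_t(x)$ does not depend on $t$. This proves the claim on supports. Finally, $(f_t^\lambda)$ has the same length as $(K_{W_t^\lambda}g_t)$. The time derivative of this last path has support in a fixed compact set and is smooth in $\lambda$ up to $\lambda=0$. Hence this length tends to $L$ as $\lambda\to0$.
\end{proof}

\section{Slow isotopies: case of a permutation of the balls}

A \emph{box} $P\subset\Z^n$ is a product of finite intervals. We denote by $[P]$ the interior of the union of the closed unit cubes centred at its points. Permutations of $P$ are extended by the identity. A diffeomorphism \emph{induces} a permutation $\sigma$ if it sends each ball $B_p$ onto $B_{\sigma(p)}$ by a translation. It then preserves $\beta$. In this section, we prove the two following propositions.

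\begin{proposition}\label{move}
One can choose $W_0$ and $\epsilon\in(0,1/10]$, depending only on $n$, so that the following holds. Let $\phi\in\Diff([P])$ preserve volume, with $\|D\phi-I\|_{C^1}\leq\epsilon$. Let $\sigma$ be a permutation of the box $P$ with $|\phi(p)-\sigma(p)|\leq20\sqrt n$ for any $p$. Then there is a path of states $(g_t,W_t)$ from $(\phi,\phi_*W_0)$ to a state $(g,W_0)$ such that:
\begin{enumerate}
\item The diffeomorphism $g$ induces $\sigma$.
\item The path is supported in the $C$-neighbourhood of $P$.
\item The path of states and the isotopy $(g_t)$ both have length at most $C$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{routing}
Divide a cubical box $P$ of side $20lN$ into $N^n$ cubical blocks of side $20l$. Let $\sigma$ be a permutation of $P$ which sends each block into the union of the at most $3^n$ blocks which touch it, itself included. Then $\sigma$ is a product of at most $Cl$ permutations of $P$ which move each point by at most $20\sqrt n$.
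\end{proposition}

\subsection{Moves of bounded size}

\begin{lemma}\label{geometry}
Let $\phi$ and $\sigma$ be as in Proposition \ref{move}, with $\epsilon=1/10$. There is a time-dependent field $v_t$, supported in the $C$-neighbourhood of $P$ and with $\|v_t\|_{C^2}\leq A=A(n)$, whose time-one map $h_1$ is such that $h_1\phi$ induces $\sigma$.
\end{lemma}

\begin{proof}
It suffices to concatenate a bounded number of such fields. Fix an integer $M\geq100\sqrt n$ and set $\eta=1/(2M)$. Let $q(p)$ be a point of $\frac1M\Z^n$ nearest to $\phi(p)$. Let $P^+$ be the set of lattice points within a large constant distance of $P$.

We first shrink the images of the balls. For $p\in P^+$ and $x\in p+2B$, set
$$j_t(x)=(1-t)\phi(x)+t\big(q(p)+\eta(x-p)\big).$$
As $\langle Dj_t\,\xi,\xi\rangle\geq\eta|\xi|^2$, these maps are embeddings with uniformly controlled inverses. Their images lie within $1/4$ of $\phi(p)$, and the points $\phi(p)$ are at mutual distance at least $9/10$. Cut off $\partial_tj_t$ by a fixed function of $x-p$, equal to $1$ on $B$ and supported inside $2B$. This gives a field with bounded $C^2$ norm whose flow extends all the $j_t|_{B_p}$.

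We next permute the small balls $z+\eta B$, with $z\in\eta\Z^n$. For each nonzero $y\in\eta\Z^n$ with $|y|\leq21\sqrt n$, fix a compactly supported isotopy whose time-one map exchanges $\eta B$ and $y+\eta B$ by translations and is the identity on the other small balls. With translates of these finitely many isotopies, exchange $q(p)$ and $\sigma(p)+\eta e_1$ for all $p\in P$, and then $\sigma(p)+\eta e_1$ and $\sigma(p)$. In each of the two families the pairs are disjoint, since $\sigma(p)+\eta e_1\notin\frac1M\Z^n$. Sorting the pairs according to $\sigma(p)$ modulo a large constant, we get a bounded number of rounds of isotopies with disjoint supports. By the choice of $P^+$, they miss the balls which have not been shrunk.

Finally, we expand $p+\eta B$ to $B_p$, for $p\in P^+$, by reversing the first step for the identity map.
\end{proof}

\begin{proof}[Proof of Proposition \ref{move}]
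\textbf{First step: a direction in which all orbits meet the mass.} Fix a unit vector $d$ with rationally independent coordinates and $d_n>0$. By unique ergodicity of the linear flow on the torus, there exists $T$ such that $\int_0^T\beta(x+\tau d)\,d\tau\geq2$ for any $x$. As $\beta$ is Lipschitz, there exists $\delta>0$ such that
\begin{equation}\label{opaque}
\int_0^T(\phi_*\beta)(\gamma(\tau))\,d\tau\geq1
\end{equation}
whenever $\gamma$ is a unit speed curve with $|\gamma'-d|\leq\delta$ and $\phi$ preserves volume with $\|D\phi-I\|\leq\delta$. Indeed, $\phi^{-1}\gamma$ is then uniformly close to a segment of direction $d$.

\textbf{Second step: the isotopy.} Let $(h_t)$ be the flow of the field $v_t$ of Lemma \ref{geometry}. We split it so that, at each time, many horizontal slabs are undisturbed. Set $H=T+2A+1$. Let $\chi$ be a $4H$-periodic cut-off function, equal to $1$ on $[0,H]$ and to $0$ on $[2H,3H]$. Let $(h'_t)$ be the flow of $\chi(x_n)v_t$ and set $h_t''=h_t(h'_t)^{-1}$. Modulo $4H$, the map $h'_t$ is the identity where $2H<x_n<3H$, and $h''_t$ is the identity where $A<x_n<H-A$. For $0\leq t\leq1$, set
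$$g_t=h'_t\phi,\qquad g_{1+t}=h''_th'_1\phi,\qquad g_{2+t}=g=h_1\phi.$$
The velocity field $u_t$ of $(g_t)$ and the density $\rho_t=(g_t)_*\beta$ are bounded in the $C^1$ norm by some $A'=A'(n)$. Moreover, at each time, $\rho_t$ is equal to $\phi_*\beta$ or to $g_*\beta=\beta$ on a $4H$-periodic family of slabs of height greater than $T$.

\textbf{Third step: the fields.} Let $w$ be a periodic field with $\dv w=\beta-1$. Choose $L$ so large that any vector within $1+2\|w\|+2A'^2$ of $Ld$ has direction $\delta$-close to $d$ and last coordinate at least $1$. Set $W_0=Ld+w$ and $\epsilon=\min(1/10,\delta,1/L)$. Along the path we use the field
$$\phi_*W_0-\int_0^t\rho_{t'}u_{t'}\,dt'\qquad\text{for }0\leq t\leq2,$$
and for $2\leq t\leq3$ we interpolate linearly between its final value and $W_0$. By the continuity equation, the density of this field is $\rho_t$ at all times. The field stays within $1+2\|w\|+2A'^2$ of $Ld$. Hence each of its orbits crosses one of the slabs of the second step within a time $5H$, and \eqref{opaque} applies there. Thus the fields are admissible, and the last point of Lemma \ref{moser} holds with a constant depending only on $n$. As $u_t$ is bounded, the proposition follows.
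\end{proof}

\subsection{Routing}

Results of the type of Proposition \ref{routing} are due to Demaine, Fekete, Keldenich, Meijer and Scheffer \cite{De} in the plane and to Yu \cite{Yu} in higher dimensions. We give a short proof which follows their strategy. It uses the following theorem from \cite{ACG}.

\begin{theorem}[Alon--Chung--Graham]\label{acg}
Any permutation of a box with sides at most $r$ is a product of at most $(2n-1)r$ permutations, each of which exchanges disjoint pairs of adjacent points.
\end{theorem}

\begin{proof}[Proof of Proposition \ref{routing}]
Suppose that $P=\{0,\ldots,20lN-1\}^n$ and index the blocks by $b\in\{0,\ldots,N-1\}^n$. Call a permutation \emph{local} if it preserves each set of a partition $(Y_b)$ of $P$ in which $Y_b$ lies in the blocks touching $b$. Sorting the indices $b$ modulo $3$, we see from Theorem \ref{acg} that local permutations satisfy the conclusion.

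We first build a system of pipes. Divide $P$ into clusters $10y+\{0,\ldots,9\}^n$. Set $\theta(y)=\sum_j3^{j-1}y_j$. Let $Z$ be the set of the $(2l)^{n-1}$ points $\zeta\in\{0,\ldots,2l-1\}^n$ such that $\theta(\zeta)\equiv0$ modulo $2l$. For $\zeta\in Z$ and blocks $b$ and $b+e$, with $e\in\{-1,0,1\}^n$ nonzero, the pipe $(b,b+e,\zeta)$ will consist of one point in each of the clusters of index $2lb+\zeta+te$, for $0\leq t<2l$. Given $y$ and $e$, the congruence $t\theta(e)\equiv\theta(y)$ has at most $3^n$ solutions, because $0<|\theta(e)|\leq3^n$. Hence each cluster is visited at most $9^n$ times. We can therefore choose disjoint pipes, and at least $(2l)^n$ points of each block remain free.

Consider the bipartite multigraph which has, for each $p$, an edge from the block of $p$ to the block of $\sigma(p)$. It is regular, so it is a union of disjoint perfect matchings by K\"onig's theorem. After composition on both sides with local permutations, we can thus suppose that $\sigma(b,z)=(\sigma_z(b),z)$, where $z$ is the position inside the block. Splitting the positions into $2\cdot10^n$ sets and conjugating by local permutations, we reduce to the case where $\sigma$ moves only free points and is described by $l(2l)^{n-1}$ permutations of the blocks. Denote them by $\sigma_{i,\zeta}$, with $1\leq i\leq l$ and $\zeta\in Z$.

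Define a permutation $\pi_i$ as follows. Whenever $b'=\sigma_{i,\zeta}(b)\neq b$, it advances the points of the pipe $(b,b',\zeta)$ by one step, and sends the last one to the first point of the pipe $(b',\sigma_{i,\zeta}(b'),\zeta)$. It moves each point by at most $20\sqrt n$. Let $Y_b$ consist of the free points of the block $b$, the first halves of the pipes which leave $b$ and the second halves of the pipes which enter $b$. During $\pi=\pi_l\cdots\pi_1$, a point crosses the middle of a pipe at most once. Hence, for $b\neq b'$, the permutation $\pi$ sends exactly $\sharp\{(i,\zeta):\sigma_{i,\zeta}(b)=b'\}$ points from $Y_b$ to $Y_{b'}$, as $\sigma$ does. Therefore $\sigma=\alpha\pi\alpha'$, where $\alpha$ and $\alpha'$ preserve each $Y_b$ and so are local.
\end{proof}

\section{Slow isotopies: case where the balls are fixed}

This section, in which the hypothesis $n\geq3$ is essential, is devoted to the following proposition.

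\begin{proposition}\label{massless}
Let $r\geq1$ be an integer and $P$ a box. Let $k$ be the end of an isotopy from the identity, supported in $[P]$ and of length at most $r$. Suppose that $k$ is the identity on all the balls. Then the identity is joined to $k$ by an isotopy of length at most $Cr$ which preserves $\beta$ and is supported in the $1$-neighbourhood of $[P]$.
\end{proposition}

Fix a periodic diffeomorphism $\Pi$ from $\R^n-\bigcup(p+\frac12B)$ to $\R^n-\Z^n$ which is radial in each ball and is the identity outside the balls. If a diffeomorphism $k$ is the identity near $\Z^n$, denote by $\hat k$ the extension of $\Pi^{-1}k\Pi$ by the identity. The map $k\mapsto\hat k$ is a homomorphism, $\hat k$ preserves $\beta$, and $\hat k=k$ if $k$ is the identity on the balls.

\begin{lemma}\label{fragment}
The diffeomorphism $k$ of Proposition \ref{massless} is a product of at most $C$ factors of the following form: a product of elements of groups $\Diff([P_i])$, each equal to the identity near $\Z^n$, where the boxes $P_i\subset P$ have sides at most $19r$ and are at mutual distance greater than $3$.
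\end{lemma}

\begin{lemma}\label{onebox}
Let $P$ be a box with sides at most $r$ and let $k\in\Diff([P])$ be the identity near $P$. Then the identity is joined to $\hat k$ by an isotopy of length at most $Cr$ which preserves $\beta$ and is supported in the $1$-neighbourhood of $[P]$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{massless}]
For each factor given by Lemma \ref{fragment}, apply Lemma \ref{onebox} in all the boxes $P_i$. The resulting isotopies have disjoint supports. Reparametrize them to have speed at most $Cr$ and run them simultaneously.
\end{proof}

\begin{proof}[Proof of Lemma \ref{fragment}]
Let $v_t$ generate the given isotopy. Sorting the cubes $rz+(-r,r)^n$ according to $z\in\Z^n$ modulo $30$, we get a partition of unity $\psi_1,\ldots,\psi_J$, with $J=30^n$, in which each function is supported in cubes of side $2r$ at mutual distance at least $28r$. For $0\leq j\leq J$, let $k^j$ be the time-one map of $(\psi_1+\cdots+\psi_j)v_t$. The maps $k^j$ and $k^{j-1}$ have the same germ at any point further than $r$ from $\supp\psi_j$.

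For each $p\in P$ and each germ at $p$ of one of the $k^j$, choose a path of germs of embeddings from this germ to the identity. We require that the image of $p$ move in $[P]$ with speed at most $2r$, that the path depend only on $p$ and the germ, and that it be constant if the germ is the identity. By general position, we can suppose that, for each $j$, the images of distinct points of $P$ never meet. Cut off the velocity fields of these paths in balls of a common small radius around the moving points. For each $j$, this gives a field of norm at most $3r$, which we append to $(\psi_1+\cdots+\psi_j)v_t$.

We obtain isotopies $(F^j_t)_{0\leq t\leq2}$ of length at most $4r$, supported in $[P]$, such that $F_2^j$ is the identity near $\Z^n$, $F^0_2=\Id$ and $F_2^J=k$. The fields generating $F^j$ and $F^{j-1}$ agree outside the $4r$-neighbourhood of $\supp\psi_j$. Hence the isotopy $(F_t^{j-1})^{-1}F_t^j$ is supported in the $8r$-neighbourhood of this set. The ends of these isotopies are the required factors.
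\end{proof}

It remains to prove Lemma \ref{onebox}. Set $\Omega=[P]-P$. Call a unit vector \emph{steep} if it makes an angle smaller than $1/(10r)$ with $e_n$. For such a vector $u$, denote by $\Lambda_u$ the set of points $x\in\Omega$ such that the half-line $x+\R_+u$ meets $P$. For almost every $u$, this is a closed one-dimensional submanifold of $\Omega$. As $n\geq3$, a given smooth curve in $\Omega$ misses $\Lambda_u$ for almost every $u$. The next lemma adapts an argument of Burago, Ivanov and Polterovich \cite{BIP}.

\begin{lemma}\label{bruhat}
Any $k\in\Diff(\Omega)$ is a product of three elements, each of which belongs to $\Diff(\Omega-\Lambda_u)$ for some steep vector $u$.
\end{lemma}

\begin{proof}
Choose two such submanifolds $\Lambda$ and $\Lambda'$, with $\Lambda'$ disjoint from $\Lambda\cup k(\Lambda)$. Let $\mathcal U$ be the set of $g\in\Diff(\Omega)$ such that $g(\Lambda)\cap\Lambda'=\emptyset$, and let $\mathcal U_0$ be the path component of the identity in $\mathcal U$.

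Two elements $g$ and $g'$ of $\mathcal U$ lie in the same path component if and only if
\begin{equation}\label{coset}
g'=agb,\qquad a\in\Diff(\Omega-\Lambda'),\quad b\in\Diff(\Omega-\Lambda).
\end{equation}
This condition is clearly sufficient. Conversely, take a path $(g_t)$ in $\mathcal U$ starting from $g$. Multiply its velocity field by a function equal to $1$ near the closed set $\bigcup_tg_t(\Lambda)$ and to $0$ near $\Lambda'$. The resulting flow $(a_t)$ satisfies $a_tg=g_t$ near $\Lambda$, which gives \eqref{coset}. If $n\geq4$, a generic isotopy from the identity to $k$ stays in $\mathcal U$, and the lemma follows.

Suppose that $n=3$. Along a generic isotopy, the image of $\Lambda$ crosses $\Lambda'$ finitely many times. Take $g\in\mathcal U$ and an arc from $g(\Lambda)$ to $\Lambda'$ whose interior misses both. A \emph{finger move} along this arc is an isotopy, supported in a tubular neighbourhood of the arc, which pushes $g(\Lambda)$ along the arc just across $\Lambda'$. Making the neighbourhood thinner does not change the component of $\mathcal U$ that is reached.

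We claim that any $g\in\mathcal U$ can be brought into $\mathcal U_0$ by simultaneous finger moves along disjoint arcs. If this holds for $g$, it holds for the element $g'$ of \eqref{coset}: it suffices to transport the arcs by $a$. So we can argue by induction on the number of crossings. Up to a path in $\mathcal U$, one more crossing is a finger move along a short arc. By general position, we can take this arc disjoint from the previous ones, and then take disjoint tubular neighbourhoods. Up to a path in $\mathcal U$ supported in the new neighbourhood, this move is undone by a finger move along an arc inside that neighbourhood. Adding this arc to the previous ones proves the claim.

Apply the claim to $k$. Choose a steep vector $u$ such that $\Lambda_u$ misses the arcs, and take the fingers thin enough to miss $\Lambda_u$. We get $c\in\Diff(\Omega-\Lambda_u)$ with $ck\in\mathcal U_0$. By \eqref{coset}, $k=c^{-1}ab$.
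\end{proof}

\begin{proof}[Proof of Lemma \ref{onebox}]
\textbf{First step: reduction to $\Diff(\Omega)$.} Let $(k_t)$ be an isotopy in $[P]$ from the identity to $k$. Its germs at $P$ form a loop in a space which is homotopy equivalent to the product of $SO(n)^P$ with a space of ordered configurations of points of $[P]$. This configuration space is simply connected, as $n\geq3$. Let $(\tau_t)$ rotate through a full turn each ball $B_p$ for which the loop in $SO(n)$ is essential, the rotation being cut off radially in $p+2B$. This isotopy preserves $\beta$ and has length at most $2$, and $\hat\tau_1=\tau_1$. The loop of germs of $(\tau_t^{-1}k_t)$ is contractible. By isotopy extension with parameters, $\tau_1^{-1}k\in\Diff(\Omega)$. By Lemma \ref{bruhat}, we can therefore suppose that $k\in\Diff(\Omega-\Lambda_u)$, with $u$ steep.

\textbf{Second step: sweeping the support away from the balls.} Let $S$ be the open $1/4$-neighbourhood of the top face of $[P]$. It is convex and misses all the balls. From each point of $\supp k$, draw the segment of direction $u$ which ends on the hyperplane of this face. These segments stay within $1/9$ of $[P]$, and their union $E$ is a compact set disjoint from $\Z^n$.

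The preimage under $\Pi$ of such a segment has length at most $Cr$. Indeed, the segment meets at most $Cr$ balls. In each of them, its distance to the centre is monotone on at most two intervals, and it subtends an angle at most $\pi$ at the centre.

Consider the unit vector field which directs the preimages of the lines of direction $u$. Cut it off by a function equal to $1$ on $\Pi^{-1}(E)$ and supported in a small neighbourhood of this compact set. Its flow preserves $\beta$ and has speed at most $1$. Each point of $\supp\hat k$ reaches the hyperplane within a time $Cr$, and then remains in $S$. Hence the flow at time $Cr$ conjugates $\hat k$ to an element of $\Diff(\R^n)$ supported in $S$. Proposition \ref{shrink} joins this element to the identity by an isotopy of length at most $Cr$ supported in $S$, and such an isotopy preserves $\beta$.
\end{proof}

\section{Slow isotopies: general case}\label{general}

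\begin{proof}[Proof of Theorem \ref{main}]
Let $f\neq\Id$ and $a=\ell(f)>0$. Take an isotopy from the identity to $f$ of length at most $2a$. As $G$ is connected, we can write $f=f_1\cdots f_m$, with $f_i\in G$ and $\|Df_i-I\|_{C^1}\leq\epsilon$. Fix a closed cube $Q_0\subset Q$, of side at least $1/2$, which supports all the isotopies involved. Set $N=\max(1,\lfloor1/(4a)\rfloor)$, so that $1/N\leq8a$.

Let $R$ be large. Denote by $\phi$ and $\phi_i$ the conjugates of $f$ and $f_i$ by the homothety of ratio $R$. We still have $\|D\phi_i-I\|_{C^1}\leq\epsilon$. In what follows, $C_f$ denotes constants which depend on the above choices but not on $R$. Take a cubical box $P$ of side $20lN$ such that $[P]$ contains $RQ_0$ and lies in its $C_f$-neighbourhood. For $R$ large, $R/(2N)\leq20l\leq8aR$. We will join $(\phi,\phi_*W_0)$ to $(\Id,W_0)$ by three paths of states.

\textbf{First step: discretization.} Following Lax \cite{La}, consider the matrix whose entry $(p,q)\in P\times P$ is the volume of the part of the unit cube centred at $p$ that $\phi_i$ sends into the unit cube centred at $q$. It is doubly stochastic. By Birkhoff's theorem, there is a permutation $\sigma_i$ of $P$ such that all the entries $(p,\sigma_i(p))$ are positive. Then $|\phi_i(p)-\sigma_i(p)|\leq2\sqrt n$. Proposition \ref{move} gives a path from $(\phi_i,(\phi_i)_*W_0)$ to a state $(g_i,W_0)$, where $g_i$ induces $\sigma_i$.

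Act on this path by $\phi_1\cdots\phi_{i-1}$ on the left and by $g_{i+1}\cdots g_m$ on the right, and concatenate the results for $i=m,\ldots,1$. We get a path from $(\phi,\phi_*W_0)$ to $(g,W_0)$, where $g=g_1\cdots g_m$. The Lipschitz constants of the $\phi_i$ do not depend on $R$. Hence this path and its underlying isotopy have length at most $C_f$.

\textbf{Second step: permutation of the balls.} The permutation $\sigma$ induced by $g$ moves each point by at most $aR+C_f$. If $N>1$, this is smaller than $2aR\leq20l$ for $R$ large. So Proposition \ref{routing} applies, and it applies trivially if $N=1$. Use Proposition \ref{move}, with the identity in place of $\phi$, for each of the resulting factors of $\sigma$. Concatenating right translates of these paths, we get a path from $(\Id,W_0)$ to a state $(h,W_0)$, where $h$ induces $\sigma$. This path and its underlying isotopy have length at most $CaR$.

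\textbf{Third step: the massless part.} The diffeomorphism $k=gh^{-1}$ is the identity on all the balls. It is the end of an isotopy of length at most $CaR+C_f$, supported in the $C$-neighbourhood of $P$. Proposition \ref{massless}, applied in a slightly larger box, gives an isotopy $(k_t)$ from the identity to $k$ which preserves $\beta$ and has length at most $CaR+C_f$. The map $K_{W_0}$ commutes with integer translations, hence is Lipschitz. Thus the path of states $(k_th,W_0)$, from $(h,W_0)$ to $(g,W_0)$, also has length at most $CaR+C_f$.

The three paths are supported in the $C_f$-neighbourhood of $RQ_0$. By Proposition \ref{regular}, for $R$ large, the identity is joined to $\phi$ by a volume-preserving isotopy supported in $RQ$, of length at most $CaR+C_f$. Scaling back, we obtain
$$\lv(f)\leq Ca+\frac{C_f}{R}.$$
It remains to let $R$ tend to $+\infty$.
\end{proof}

\section{Slow isotopies: case of dimension three}\label{three}

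To prove Theorem \ref{sharp}, we need the following classical result.

\begin{lemma}\label{ek}
Let $X$ and $Y$ be compact subsets of $\R^3$, with open neighbourhoods $U$ and $V$. For any $\eta>0$, there exists $\delta>0$ with the following property. If a diffeomorphism $g$ of $\R^3$ is the identity on $V$ and $\|g-\Id\|\leq\delta$, then there is a diffeomorphism $u$ supported in $U$, with $\|u-\Id\|\leq\eta$, which is equal to $g$ near $X$ and to the identity near $Y$.
\end{lemma}

With a homeomorphism $u$, this follows from the deformation theorem of Edwards and Kirby (Theorem 5.1 in \cite{EK}). One then smooths $u$: a homeomorphism between smooth $3$-manifolds which is a diffeomorphism near a closed set can be approximated by diffeomorphisms which agree with it near this set (see \cite{Moi,Mun,Ha}).

\begin{proof}[Proof of Theorem \ref{sharp}]
By Theorem \ref{main}, it suffices to prove that $\ell(f)\leq C\|f-\Id\|$. We may use isotopies with compact support in $\R^3$. Indeed, there is a $1$-Lipschitz diffeomorphism from $\R^3$ to $Q$ which is the identity on $\supp f$, and conjugation by it does not increase lengths. By scaling, it is then enough to find $\delta>0$ such that any compactly supported diffeomorphism $g$ of $\R^3$ with $\|g-\Id\|\leq\delta$ is the end of an isotopy of bounded length.

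Colour the cubes of the unit grid with colours $1,\ldots,8$ according to their position modulo $2$, and set $a_j=2^{-j-2}$. Suppose that $g$ is close to the identity, and equal to it on the $a_{j-1}$-neighbourhood of the cubes of colour less than $j$. For each cube of colour $j$, apply Lemma \ref{ek} with the following sets. The set $X$ is the closed $a_j$-neighbourhood of the cube and $U$ is its open $1/4$-neighbourhood. The set $V$ is the open $a_{j-1}$-neighbourhood of the cubes of smaller colour, and $Y$ is the part of $\overline U$ within $a_j$ of these cubes. Take $u=\Id$ if $g$ is the identity on $U$.

The diffeomorphisms obtained have disjoint supports. Denote their product by $u_j$. Then $u_j^{-1}g$ is close to the identity, and equal to it on the $a_j$-neighbourhood of the cubes of colour at most $j$. Up to translation, only eight configurations of sets occur. Hence, for a universal $\delta$, eight such steps give $g=u_1\cdots u_8$.

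Each $u_j$ is supported in disjoint cubes of side $3/2$. By Cerf's theorem, its restriction to each of them is isotopic to the identity. Proposition \ref{shrink}, applied simultaneously in these cubes, joins $u_j$ to the identity by an isotopy of bounded length.
\end{proof}

\end{document}
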